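# ARITHMETICITY OF MONODROMY GROUPS VIA AN EXCHANGE LEMMA

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study cyclic covers of $\mathbb P^n$ of degree $d\ge 3$ branched, with arbitrary multiplicities, along $m\geq n+3$ hyperplanes in general position. We prove that the monodromy group of a primitive eigenspace of the middle cohomology is arithmetic as soon as $m\ge C(\log d)^4$, where $C$ is an absolute constant. No resonance condition is imposed, and many of the groups obtained are cocompact lattices. In particular, the unitary case of Xu's Zariski density theorem improves to a finite index theorem for all but finitely many pairs $(n,m)$. The main ingredient is an exchange lemma for the Burau representation, which takes the place of unipotent elements.

## 1. Introduction

The monodromy group of a family of projective varieties preserves the integral cohomology of a fiber. Once its Zariski closure is known, one can ask whether it is *arithmetic*, that is, of finite index in the integral points of that closure. Most known proofs of arithmeticity construct unipotent elements. They cannot apply when the invariant form has a definite Galois conjugate, because the arithmetic group then has no nontrivial unipotent element.

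This paper proves arithmeticity for cyclic covers of projective spaces, including in that situation. We begin with a special case of our main result, Theorem 2.1. Let $r\mid m$ and $m\ge n+3$. Consider the family of covers $X: y^r=\lambda_1\cdots\lambda_m$ of $\mathbb P^n$, where the $\lambda_i$ are linear forms in general position. For $d\mid r$, let $V_d\subset H^n(X,\mathbb Q)$ be the summand on which the covering group acts through characters of order $d$. For $d\geq3$ it is a Hermitian space over $\mathbb Q(\zeta_d)$, and its integral classes form a lattice $L_d$.

**Theorem 1.1.** *There is an absolute constant $m_0$ with the following property. If $m\ge m_0$, $r\mid m$ and $1\le n\le m-3$, then the monodromy group acting on $\bigoplus_{d\mid r,\ d\ge3}V_d$ has finite index in $\prod_{d\mid r,\ d\ge3}\mathrm U(L_d)$.*

Xu [16, Theorem 2.1(2)] proved that the connected algebraic monodromy group of the $i$-th eigenspace is $\mathrm{SU}(p_i,q_i)$, for $1\le i<r/2$ and $mi\ge2r$. For $m\ge m_0$, Theorem 1.1 replaces density by finite index, treats these eigenspaces simultaneously, and removes the condition $mi\ge 2r$. That condition excludes the case $r=m$, $i=1$, in which the form is definite. We therefore obtain:

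**Corollary 1.2.** *For $r=m\ge m_0$, the monodromy group of $V_m$ is a cocompact arithmetic lattice in $\mathrm U(V_m\otimes\mathbb R)$.*

For $n=1$, arithmeticity is due to A'Campo [1] for double covers. Venkataramana [14, 15] proved it for covers of degree $d$ with more than $2d$ finite branch points and multiplicities prime to $d$; see also Menet–Nguyen [10]. These proofs use unipotent elements. Theorem 2.1 replaces the linear bound by $C(\log d)^4$, allows all multiplicities, and holds in every dimension. Some lower bound on $m$ is needed when $n=1$, because of the non-arithmetic examples of Deligne and Mostow (see [3, 9] and [15, §1]).

We do not treat the quadratic character, and we have not computed our constants, which are large. We also do not settle the following question.

**Question 1.1.** Does Theorem 2.1 hold whenever $2\le n\le m-4$, with no bound relating $m$ and $d$?

**Strategy of the proof:** Grouping branch points reduces the problem to a braid group with about $(\log d)^2$ strands of the same weight. Braids can add and multiply the coordinates of a vanishing cycle, but each operation leaves unwanted coordinates on further strands. The exchange lemma frees those strands again. This lets us produce exponentially many algebraic integers on few strands. A spectral gap argument shows that these integers suffice to generate an arithmetic group of fixed rank. Strong approximation then enlarges this group one dimension at a time.

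The doubling in the exchange lemma resembles Whitehead's lemma, and the reuse of strands is inspired by reversible computation [2]. The enlargement step is an anisotropic version of an inductive lemma in [15, §2], proved by Kneser's method [6].

**Organisation of the paper:** Section 2 states the main result and reduces it to braids. Section 3 proves the exchange lemma and derives its consequences. Section 4 completes the proofs.

**Notation:**

- $\zeta$ is a primitive $d$-th root of unity, $\mu=\langle\zeta\rangle$, $E=\mathbb Q(\zeta)$ and $\mathcal O=\mathbb Z[\zeta]$. The real subfield of $E$ is $F$. We put $j=\lceil\log_2d\rceil\geq 2$.
- Hermitian spaces are nondegenerate and defined over $E$. We do not distinguish between proportional forms. A space has *real index* $\ge q$ if, at some real place of $F$, both entries of its signature are $\ge q$.
- A group of isometries is *full on* a nondegenerate subspace $U$ if it contains an arithmetic subgroup of $\mathrm{SU}(U)$, acting trivially on $U^\perp$.
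- A *pseudo-reflection* is an element $\tau$ with $\tau-1$ of rank one. Its *direction* is the image of $\tau-1$.

## 2. Geometric Constructions and Cables

### 2.1. General set up and statement of the main result

Fix $1\le n\le m-3$ and roots of unity $t_1,\dots,t_m\ne1$ with product $1$. Suppose they generate the group $\mu$ of order $d\ge3$. Write $t_i=\zeta^{\kappa_i}$ with $0<\kappa_i<d$, and consider the covers
$$X:\ y^d=\lambda_1^{\kappa_1}\cdots\lambda_m^{\kappa_m}$$
over the space of $m$-tuples of linear forms in general position. The $\zeta$-eigenspace $V$ of $H^n(X,E)$ is a Hermitian space of dimension $\binom{m-2}{n}$. It is the middle cohomology of a rank one local system on the complement of the hyperplanes. The monodromy group $\Gamma\subset\mathrm U(V)$ preserves an $\mathcal O$-lattice $L_V$.

**Theorem 2.1.** *There is an absolute constant $C$ such that $\Gamma$ has finite index in $\mathrm U(L_V)$ whenever $m\ge C(\log d)^4$.*

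Determinants of elements of $\mathrm U(L_V)$ are roots of unity. So it suffices to show that $\Gamma$ is full on $V$.

### 2.2. Coloured braids

For $n=1$, put the last point at infinity. Up to scalars in $\mu$ and complex conjugation, the monodromy is the reduced Gassner representation [3, 15]. We use the following model of it.

Give $m-1$ strands the colours $t_1,\dots,t_{m-1}$, and attach a coordinate to each strand. The *crossing* of adjacent strands with colours $(a,b)$ interchanges the colours and acts on their coordinates by
$$(x,y)\longmapsto((1-b)x+y,\ bx).\tag{1}$$
Crossings satisfy the braid relations. They preserve the sum of the coordinates and, by direct substitution, the form
$$\langle v,w\rangle=\sum_i\frac{t_i}{1-t_i}v_i\bar w_i-\sum_{i>l}v_i\bar w_l.\tag{2}$$
Let $W\subset E^{m-1}$ be the space of vectors with sum zero. It has the basis $e_i=(0,\dots,1,-1,\dots,0)$, with the $1$ in place $i$. On $W$ the form is skew-Hermitian, and it is nondegenerate because $t_1\cdots t_{m-1}\ne1$.

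Let $\Gamma_W$ be the image of the pure braid group. It is generated by pseudo-reflections, including one with direction $e_i$ for each $i$. Since $\langle e_i,e_{i+1}\rangle\ne0$, it is absolutely irreducible.

### 2.3. The Veronese locus

The following is due to Matsumoto, Sasaki, Takayama and Yoshida [8]. For equal weights, see also [16, §§2.3, 3.3].

**Proposition 2.2.** *There is an identification $V=\wedge^nW$ under which $\Gamma$ contains $\wedge^n$ of a finite index subgroup of $\Gamma_W$. Moreover, for $i+n\le m-1$, the group $\Gamma$ contains a pseudo-reflection with direction $e_i\wedge\dots\wedge e_{i+n-1}$.*

We recall the geometry. Points $p_i\in\mathbb P^1$ define hyperplanes in $\mathbb P^n=\mathrm{Sym}^n\mathbb P^1$, and the Künneth formula gives the exterior power. For real $p_1<\dots<p_{m-1}$, the product $[p_i,p_{i+1}]\times\dots\times[p_{i+n-1},p_{i+n}]$ maps to a simplex of the arrangement. The pseudo-reflection is the Picard–Lefschetz transformation for the collapse of that simplex.

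By irreducibility, the form on $V$ is proportional to the one induced from $W$.

### 2.4. Cables

We first find many groups of strands with the same total colour. The proof is a variant of the sunflower argument [4].

**Lemma 2.3.** *A list of $m'\ge48Nj^2$ elements of $\mu\setminus\{1\}$ has $N$ disjoint sublists, each of size at most $2j$, with a common product $t\ne1$.*

*Proof.* Suppose not, and put $s=2j$. For each $t\ne1$, choose a maximal disjoint family of sublists of size $\le s$ with product $t$. Its union has fewer than $Ns$ elements and meets every such sublist.

Let $f_i$ be the largest number of sublists of size $i\le s$ with a common product. At most $Nsf_{i-1}$ of them have a given product $t\ne1$. Deleting an element from a sublist with product $1$ leaves a product $\ne1$. So at most $(m'/i)Nsf_{i-2}$ have product $1$, and none do if $i=1$.

The ratios $g_i=f_i/\binom{m'}i$ therefore satisfy $g_0=1$, $g_1\le 1$ and
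$$g_i\le\frac{4Ns^2}{m'}\max(g_{i-1},g_{i-2})\le\tfrac13\max(g_{i-1},g_{i-2}).$$
Thus $g_s\le3^{-j}<1/d$, contradicting the pigeonhole principle. □

Suppose $m\ge 48Nj^2+j+1$. Set aside at most $j$ of the colours $t_1,\dots,t_{m-1}$ that generate $\mu$, and apply the lemma to the rest. Reorder the strands so that the $N$ sublists, called *cables*, come first and occupy consecutive strands. They occupy at most $m/48$ strands in all.

Replace each cable by one strand of colour $t$. Let $W'$ be the resulting space, and let $\Gamma'$ be the image of the group of all braids that preserve the sequence of colours.

**Lemma 2.4.** *There is an isometric embedding $W'\subset W$ such that $\Gamma_W$ is full on every subspace on which $\Gamma'$ is full.*

*Proof.* On a cable with colours $a_1,a_2,\dots$, put
$$\mathbf f=(1-t)^{-1}\big(1-a_1,\ a_1(1-a_2),\ a_1a_2(1-a_3),\dots\big).$$
Replace the coordinate $x$ of the corresponding strand by $x\mathbf f$. By (1) and (2), this map is an isometry, and it intertwines pure braids with their cablings. The orthogonal complement of its image consists of the vectors supported on the cables with sum zero on each cable. A cabled pure braid multiplies each of these summands by an element of $\mu$. Passing to a subgroup of finite index proves the lemma. □

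## 3. An Exchange Lemma

In this section we work in $W'$. Thus $N$ strands of colour $t\ne1$ are followed by strands whose colours generate $\mu$. Put $\eta=1-t$ and $B=\eta\langle\ ,\ \rangle$.

### 3.1. Roots and tails

A *word* is a finite sequence of elements of $\mathcal O$, called its *letters*. We place it on the first strands and pad it with zeros. Commas denote concatenation, and $\Sigma A$ is the sum of the letters of $A$. A *block* is a run of consecutive letters with sum zero. A *pair* with value $a$ is a block $(a,-a)$. We assume that $N$ exceeds the lengths of all words that occur; these lengths are counted in Propositions 3.4 and 4.5.

For single letters, $B(a,b)=ta\bar b$. If $A$ and $A_1$ have the same length, then
$$B\big((A,A'),(A_1,A_1')\big)=B(A,A_1)+B(A',A_1')-\eta\,\Sigma A'\,\overline{\Sigma A_1}.\tag{3}$$
In particular, inserting a block $\xi$ anywhere in a word $A$ adds $B(\xi,\xi)$ to $B(A,A)$.

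If $\Sigma x=0$ and $B(x,x)=1+t$, define an isometry of $W'$ by
$$\sigma_x(v)=v-B(v,x)x,\qquad\text{so that}\qquad \sigma_x^{-1}(v)=v-t^{-1}B(v,x)x.$$
Call $x$ a *root* if $\sigma_x\in\Gamma'$. The crossings on the first $N$ strands are the $\sigma_{e_i}$, so $\pm e_i$ are roots. Every word in the $\Gamma'$-orbit of a root is a root.

Call a word $T$ a *tail* if $(-1,T)$ is a root. Then $\Sigma T=1$, and $B(T,T)=t$ by (3). Examples are $(1)$, $(\eta,t)$ and $(t^{-1},-t^{-1}\eta)$.

**Lemma 3.1.** *The following moves take roots to roots, and hence tails to tails:*

1. *inserting or deleting a zero, or applying a crossing;*
2. *moving a block, multiplying a block by an element of $\mu$, or multiplying a pair by $-1$;*
3. *replacing a letter $a$ by the word $aT$, where $T$ is a tail, or the reverse.*

*Proof.* (1) A crossing takes $(0,y)$ to $(y,0)$.

(2) Successive crossings take $(\xi,y)$ to $(y,t\xi)$ when $\xi$ is a block. So blocks can be moved, up to powers of $t$. Move $\xi$ to the end of the word. Inverse crossings carry it unchanged across strands with coordinate zero. At a strand of colour $b$, crossings give $(\xi,0)\mapsto(0,b\xi)\mapsto(b\xi,0)$, and we can then return. The available colours generate $\mu$, so we can multiply $\xi$ by any element of $\mu$. Finally, a crossing multiplies a pair by $-t$.

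(3) Insert zeros after $a$ to get a root $y$. Place $x=(-1,T)$ so that its first letter is on the strand of $a$. Then $B(y,x)=-ta$ and $\sigma_x^{-1}y=y+ax$. This replaces $(a,0,\dots,0)$ by $(0,aT)$. □

### 3.2. Exchanging blocks

**Lemma 3.2 (Exchange lemma).** *Let $\alpha$ and $\beta$ be blocks with $B(\alpha,\alpha)=B(\beta,\beta)$. Suppose that $\alpha$ occurs in some tail and that $(T,\beta,-\beta)$ is a tail. Then $(T,\alpha,-\alpha)$ is a tail.*

*Proof.* Let $(S,\alpha)$ be a tail. Substituting both tails in the root $(-1,1)$ gives the root $(-T,-\beta,\beta,S,\alpha)$. After moving blocks, we see that $(-P,P')$ is a root, where
$$P=(T,-\alpha,-\beta),\qquad P'=(S,-\beta).$$
The equality of norms gives $B(P,P)=t$.

Consider the roots $y=(-P,0,P')$ and $y'=(0,-P,P')$, where $0$ is a run of zeros as long as $P$. By (3), $B(y-y',y')=-B(P,P)=-t$. Hence $B(y,y')=1$, and
$$\sigma_{y'}y=y-y'=(-P,P,0)$$
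is a root. Thus $(-T,\alpha,\beta,T,-\alpha,-\beta)$ is a root. Moving blocks turns it into
$$(-T,-\beta,\beta,\ T,\alpha,-\alpha).$$
The first part is $-1$ times the tail $(T,\beta,-\beta)$. By Lemma 3.1(3), it can be replaced by the letter $-1$. □

The word $S$, however long it was, does not appear in the conclusion.

### 3.3. Computing with tails

Let $c(a_1,\dots,a_s)$ be the least length of a tail containing disjoint pairs with values $a_1,\dots,a_s$. This *cost* does not change when any $a_i$ is multiplied by an element of $\pm\mu$.

**Lemma 3.3.**

1. *If $a$ is a letter of a tail of length $\ell$, then $c(ab)\le\ell+c(b)$. Also $c(\eta^2)\le7$.*
2. *$c(\eta a_1,\dots,\eta a_s)\le1+\sum c(a_i)$.*
3. *Let $b_1,\dots,b_{s'}$ be sums of terms $za_i$ with $z\in\pm\mu$, with $u$ terms in all. Then $c(\eta^6b_1,\dots,\eta^6b_{s'})\le c(a_1,\dots,a_s)+O(u+s')$.*
4. *$c(\eta^2\bar a)\le c(a)+8$.*
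5. *The word $(a_1,\dots,a_s)$ occurs in a tail of length $c(a_1,\dots,a_s)$.*

*Proof.* (1) The first claim is Lemma 3.1(3). For the second, substitute $(t^{-1},-t^{-1}\eta)$ into the first letter of $(\eta,t)$, and then substitute $(\eta,t)$ four times, to obtain the tail
$$(t^{-1}\eta,\ -t^{-1}\eta^3,\ -\eta^3,\ -t\eta^2,\ t\eta^2,\ t^2\eta,\ t^2).$$

(2) Substitute into the tail $(\eta,t\eta,\dots,t^{s-1}\eta,t^s)$.

(3) Substitute a tail as in (2) into each letter $a_i$. Then use (1) and Lemma 3.1(2) to obtain a pair with value $\eta^3za_i$ for each term. For each sum, insert a letter $y=0$. Bring the relevant pairs, one at a time, to the left of $y$ in the form $(-w,w)$, and apply the crossing $(w,y)\mapsto(y+\eta w,tw)$. This produces the letter $\eta^4b_l$, which (1) turns into a pair with value $\eta^6b_l$.

(4) Take a root $x=(0,-1,T,a,-a)$. Let $y=(-1,0,\dots,0,1,0)$, with the $1$ on the strand of $a$. Then $B(y,x)=t\bar a$, so $\sigma_xy=(-1,t\bar a,\dots)$. Now apply (1).

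(5) A crossing moves a letter one step to the right and multiplies it by $t$, whatever letter it passes. Gather the first letters of the pairs at the right end, starting with the last pair. The resulting powers of $t$ can be compensated beforehand. □

We will use the following consequence. Let $P$ be a fixed polynomial with coefficients in $\mathbb Z[t^{\pm1}]$, and let the $a_i$ be letters of tails of length at most $\ell$. Then, for all $e$ larger than a constant depending on $P$,
$$c\big(\eta^eP(a_1,\bar a_1,a_2,\bar a_2,\dots)\big)=O_P(\ell+e).\tag{4}$$

### 3.4. Integers of small cost

**Proposition 3.4.** *For each integer $Q\ge8$ there is a constant $C_Q$ with the following property. Suppose $N\ge C_Qj^2$, and let $a\in\mathcal O$ have all its conjugates of modulus at most $Q^j$. Then $c(\eta^{30j}a)\le C_Qj$.*

*Proof.* Put $Z=(2Q)^j$. Let $\mathcal P_l$ be the set of $p\in\mathbb Z[z^{\pm1}]$ whose exponents lie among $2^l$ consecutive integers and whose coefficients have modulus at most $Z$. Write $|p|^2=p(z)p(z^{-1})$.

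*Step 1: $a=p(\zeta)$ for some $p\in\mathcal P_j$.* We have $a=\sum_{i<d}x_i\zeta^i$ with $x_i=d^{-1}\mathrm{Tr}_{E/\mathbb Q}(a\zeta^{-i})$, and $|x_i|\le Q^j$. The rational relations among the $\zeta^i$ are spanned by the indicator vectors of cosets of subgroups of prime order. So $(x_i)$ differs from an integral representation of $a$ by a rational combination of fewer than $d$ such vectors. Rounding the coefficients of this combination gives an integral representation with coefficients at most $Q^j+d\le Z$.

*Step 2: rational integers.* Start with pairs of values $(0,\eta^2)$. Apply Lemma 3.3(3) $3j+1$ times, to maps $(x,u)\mapsto(2Qx+bu,u)$ with digits $|b|<2Q$. Since $2+6(3j+1)\le22j$, we get a bound $\ell_0=O_Q(j)$ with
$$c(\eta^J\nu)\le\ell_0\qquad(\nu\in\mathbb Z,\ |\nu|\le Z^3,\ 22j\le J\le30j).$$

*Step 3: a sum of squares.* We claim that for $p\in\mathcal P_l$ with $1\le l\le j$ there is an identity
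$$Z^6=|p|^2+\sum_{s=1}^{3l+4}|\nu_s-h_s|^2,\qquad \nu_s\in\mathbb Z,\quad|\nu_s|\le Z^3,\quad h_s\in\mathcal P_{l-1}.\tag{5}$$
Start with $f=|p|^2$, and do the following for $i=l-1,\dots,0$. Use base $Z$ digits to write the part of $f$ with exponents in $[2^i,2^{i+1})$ as $g_0+Zg_1+Z^2g_2$, with $g_s\in\mathcal P_i$ supported on those exponents. Add $\sum_{s=0}^2|Z^s-g_s|^2$ to $f$.

This removes that part and its mirror image. Apart from constants, it adds only the terms $|g_s|^2$, which have degree $<2^i$ and coefficients at most $2^iZ^2$. The nonconstant coefficients of $f$ therefore stay below $4\cdot2^lZ^2<Z^3$, so three digits always suffice. At the end, $f$ is an integer between $0$ and $Z^6$. Lagrange's four square theorem applied to $Z^6-f$ gives (5).

*Step 4: induction.* Put $J_l=22j+7l$ and $\ell=2\ell_0+4(3j+5)$. We show that $c(\eta^{J_l}p(\zeta))\le\ell$ for all $p\in\mathcal P_l$ and $l\le j$. The case $l=0$ follows from Step 2.

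For $l\ge1$, write $p$ as a sum of two elements of $\mathcal P_{l-1}$. By induction and Lemma 3.3(2),(3), some tail of length $O(j\ell)$ contains pairs with the values
$$\eta^{J_l}p(\zeta)\qquad\text{and}\qquad\eta^{J_l}(\nu_s-h_s(\zeta)),\quad 1\le s\le 3l+4.$$
Put these pairs together to form a block $\alpha$. Let $\beta$ be the pair with value $\eta^{J_l}Z^3$. By (5), $B(\alpha,\alpha)=B(\beta,\beta)$.

By Step 2 and Lemma 3.3(2), there is a tail $(T,\beta,-\beta)$ of length at most $2\ell_0+1$. By the exchange lemma, $(T,\alpha,-\alpha)$ is a tail, and its length is at most $\ell$. This completes the induction.

All words used have length $O_Q(j^2)$. Since $J_j\le30j$, the proposition follows from Step 1. □

## 4. Proof of the Main Result

We use strong approximation for special unitary groups, and the theorems of Witt and Hasse for Hermitian forms [12]. We also use the following four results, in which $U$ is a Hermitian space of real index $\ge2$.

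**(a)** A noncentral normal subgroup of an arithmetic subgroup of $\mathrm{SU}(U)$ has finite index (Margulis [7]).

**(b)** Every arithmetic subgroup of $\mathrm{SU}(U)$ is a congruence subgroup. Centrality of the congruence kernel is due to Rapinchuk and Tomanov in the anisotropic case. The metaplectic kernel is trivial because $\mathrm{SU}(p,q)$ is not simply connected. See [13, Theorems 2, 3 and §5].

**(c)** A subgroup of an arithmetic subgroup of $\mathrm{SU}(U)$ has finite index if it meets, in finite index, the integral points of the unipotent radicals of two opposite proper parabolic $F$-subgroups (Tits, Vaserstein, Raghunathan, Venkataramana; see [15, §2]).

**(d)** For $p,q\ge2$ there are $C_0,\epsilon>0$ with the following property. Let $\pi$ be a unitary representation of $\mathrm{SU}(p,q)$ without invariant vectors, and let $u,u'$ be unit vectors fixed by the standard maximal compact subgroup. Then $|(\pi(g)u,u')|\le C_0\|g\|^{-\epsilon}$ (Cowling, Howe; see [11]).

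### 4.1. Small generators

Choose $k\in\{100,101\}$ with $t^k\ne1$. Let $R$ be the span of $e_1,\dots,e_{k-1}$ in $W'$, let $L=\sum\mathcal Oe_i$, and put $\Lambda=\mathrm{SU}(L)$. Let $D=[F:\mathbb Q]$.

At a real place $v$, write $t=e^{2\pi\sqrt{-1}\theta}$ with $0<\theta\le1/2$. The Gram matrix of $e^{-\pi\sqrt{-1}\theta}B$ on $R$ is Hermitian and tridiagonal, with eigenvalues
$$2\cos\pi\theta-2\cos(\pi l/k),\qquad0<l<k.\tag{6}$$
Let $\mathcal S$ be the set of real places with $|\eta|_v\ge1/2$. Since $\prod_v|\eta|_v\ge1$ and $|\eta|_v\le2$, we have $|\mathcal S|\ge D/2$. At these places $\theta>0.08$, so both signs occur at least eight times in (6). In particular, $R$ has real index $\ge8$.

**Proposition 4.1.** *For every $A$ there is a $Q$, depending only on $A$, with the following property. Let $0\le J\le Aj$. Let $\mathcal G$ be the set of $g\in\Lambda$ such that the matrices $\eta^{-J}(g^{\pm1}-1)$ have entries in $\mathcal O$, all of whose conjugates have modulus at most $Q^j$. Then $H=\langle\mathcal G\rangle$ has finite index in $\Lambda$.*

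*Proof.* Implied constants depend only on $A$.

*Case 1: $t$ has order $o<k$.* The vectors $u=(1,t,\dots,t^{o-1})$ and $u'=u-e_o$ are isotropic, and $B(u,u')=-1$. Let $h$ be the Hermitian form $(1+\bar t)B$, or $(\zeta-\bar\zeta)B$ if $t=-1$. Consider the maps
$$x\mapsto x+h(x,u)w-h(x,w)u-\tfrac12h(w,w)h(x,u)u,$$
where $w=2\eta^J\zeta^iw_0$ and $w_0$ is the projection of some $e_l$ to $\{u,u'\}^\perp$. For $Q$ large, these maps and their analogues for $u'$ lie in $\mathcal G$. They generate finite index subgroups of the integral points of two opposite unipotent radicals. Now apply (c).

*Case 2: $t$ has order $>k$.* By (6), $R$ is definite at some place, hence anisotropic. Put $M=2^j\ge d$. At each place choose coordinates in which the form is diagonal with entries $\pm1$. By (6), this changes norms by a factor $M^{O(1)}$. Let $G=\prod_vG_v$, where $G_v=\mathrm{SU}(p_v,q_v)$ carries a Haar measure depending only on the signature.

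*Step 1: $\Lambda\backslash G$ is compact, of volume at most $M^{O(D)}$.* Use the norm $\max_v\|x\|_v$, and let $g\in G$. For $0\ne x\in L$, the value $B(x,x)$ is a nonzero algebraic integer, so $\|g^{-1}x\|\ge1$. The lattice $g^{-1}L$ has covolume at most $M^{O(D)}$, so the product of its successive minima is at most $M^{O(D)}$. Let $\varrho$ be the least radius of a ball containing an $E$-basis of $g^{-1}L$. The last $2D$ minima are at least $\varrho$, so $\varrho\le M^{O(1)}$. Thus there is an $E$-basis $(x_i)$ in $L$ with
$$\|g^{-1}x_i\|\le M^{O(1)}.\tag{7}$$

The entries of its Gram matrix have all conjugates at most $M^{O(1)}$, so there are at most $M^{O(D)}$ possible Gram matrices. If $\delta$ is the Gram determinant, then $L$ lies between $\sum\mathcal Ox_i$ and $\delta^{-1}\sum\mathcal Ox_i$. As $L$ has $k-1$ generators, there are at most $M^{O(D)}$ possibilities for it in the basis $(x_i)$. These data determine the basis up to $\mathrm U(L)$, and $[\mathrm U(L):\Lambda]\le2d$. So the bases that occur lie in at most $M^{O(D)}$ orbits of $\Lambda$.

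For a fixed basis, any two solutions $g,g_0$ of (7) satisfy $\|g^{-1}g_0\|_v\le M^{O(1)}|\delta|_v^{-1/2}$. Since $\prod_v|\delta|_v\ge1$ and $|\delta|_v\le M^{O(1)}$, the solutions form a bounded set of volume at most $M^{O(D)}$. This proves Step 1.

*Step 2: if $H$ has infinite index and $v\in\mathcal S$, then $L^2(H\backslash G)$ has no nonzero $G_v$-invariant vector.* Suppose it has one. After convolution we may assume that it is continuous. It then tends to zero at infinity, because $H\backslash G$ covers a compact space. So some $G_v$-orbit is relatively compact. As $G_v$ is normal, $H$ is cocompact in the closed subgroup $G'=\overline{HG_v}$.

The image of $G'$ in $\Lambda\backslash G$ is compact, and it is dense by strong approximation. Hence $G=\Lambda G'$. By Baire's theorem $G'$ is open, so $G'=G$. Then $H$ has finite index, a contradiction.

*Step 3: comparison of two quotients.* Suppose $H$ has infinite index. It lies in the principal congruence subgroup $\Lambda_J$ of level $\eta^J$, whose covolume is at most $M^{O(D)}$ by Step 1. Put
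$$\Omega=\{g\in G:\ \|g_v-1\|\le M^{-C_1}\min(1,|\eta|_v^J)\ \text{for all }v\}.$$
For a suitable constant $C_1$ we have $\Omega\Omega^{-1}\cap\Lambda=\{1\}$. Also $\mathrm{vol}\,\Omega\ge M^{-O(D)}$, because $\prod_v\min(1,|\eta|_v)\ge2^{-D}$.

For each $v\in\mathcal S$, take $a_v\in G_v$ of norm $\rho=M^{C_2}$, and let $K_v$ be the standard maximal compact subgroup. Let $\psi$ be the average of the right translates of $1_\Omega$ over $\prod_{v\in\mathcal S}K_va_vK_v$, for the bi-invariant probability measure. If $g\in\Lambda_J\cap(\operatorname{supp}\psi)(\operatorname{supp}\psi)^{-1}$, then the entries of $\eta^{-J}(g^{\pm1}-1)$ are at most $\rho^2M^{O(1)}$ at every place. So all such $g$ lie in $\mathcal G$, once $Q$ is large in terms of $A$ and $C_2$.

Let $\psi_H$ and $\psi_{\Lambda_J}$ be the sums of the left translates of $\psi$ under the two groups. Unfolding the integrals shows that they have the same $L^2$-norm on their respective quotients. Apply Cauchy–Schwarz to $\psi_{\Lambda_J}$, and apply (d) at each $v\in\mathcal S$ to $\psi_H$, using Step 2. We get
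$$\frac{(\mathrm{vol}\,\Omega)^2}{\mathrm{vol}(\Lambda_J\backslash G)}\le\|\psi_{\Lambda_J}\|^2=\|\psi_H\|^2\le(C_0\rho^{-\epsilon})^{2|\mathcal S|}\,\mathrm{vol}\,\Omega.$$
Since $2|\mathcal S|\ge D$, this gives $\rho^\epsilon\le M^{O(1)}$, with an exponent independent of $C_2$. That is false for $C_2$ large. □

### 4.2. Enlarging arithmetic subgroups

**Lemma 4.2.** *Let $U$ have real index $\ge2$, let $H\subset\mathrm{SU}(U)$ be arithmetic, and let $\tau\in\mathrm U(U)$ be a pseudo-reflection. Then the group $\Phi$ generated by the $H$-conjugates of $\tau$ is full on $U$.*

*Proof.* For $g$ in the Zariski dense group $H\cap\tau^{-1}H\tau$, the commutator $\tau g\tau^{-1}g^{-1}$ lies in $\Phi\cap H$. These commutators are not all central, since $\tau$ is not scalar. Apply (a). □

**Lemma 4.3.** *Let $U_1\ne U_2$ be nondegenerate hyperplanes in a Hermitian space $(U,h)$. Suppose $U_0=U_1\cap U_2$ is nondegenerate and has real index $\ge2$. A group of isometries that preserves a lattice and is full on $U_1$ and $U_2$ is full on $U$.*

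*Proof.* Let $v_1$ be a place at which $U_0$ has index $\ge2$. All the special unitary groups below satisfy strong approximation away from $v_1$. Put $G_i=\mathrm{SU}(U_i)$, and let $l_i$ span $U_i^\perp$ for $i=1,2$. By (b), our group contains
$$\Gamma_i=G_i(F)\cap\prod_{v\ne v_1}C_{i,v}\qquad(i=1,2),$$
where $C_{i,v}=G_i(F_v)$ at real places and the product over finite places is compact and open.

The Lie algebras of $G_1$ and $G_2$ generate that of $\mathrm{SU}(U)$. So $\Delta=\langle\Gamma_1,\Gamma_2\rangle$ is Zariski dense in $\mathrm{SU}(U)$. Choose $w_0\in\Delta l_1$ whose projections to $U_0,U_1,U_2$ have nonzero norm, and let $u$ be its projection to $U_0$. The group $\Delta$ is full on $w_0^\perp$. It therefore suffices to find a congruence subgroup $\Lambda'$ of $\mathrm{SU}(U)$ with $\Lambda'w_0\subset\Delta w_0$.

Choose a finite set $\mathcal T$ of places, containing the real places and at least one finite place, so that the following hold at each $\mathfrak p\notin\mathcal T$:

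- $\mathfrak p$ is odd and unramified in $E$;
- the lattice is unimodular, and is the orthogonal sum of its part in $U_0$ and the span of $l_1,l_2$;
- $u$ and $w_0$ are integral, and $u,l_1,l_2$ have unit norm;
- $C_{i,\mathfrak p}$ is the full stabilizer of the lattice in $G_i(F_{\mathfrak p})$.

At such a place, a unimodular lattice of rank $\ge3$ has primitive vectors of every integral norm. Its special unitary group is transitive on the primitive vectors of a given norm.

The map $(g_1,g_2)\mapsto g_1g_2w_0$ to the sphere through $w_0$ is a submersion at the identity, because $u\ne0$. So for each $v\in\mathcal T\setminus\{v_1\}$ there is an open neighbourhood $\Omega_v$ of $w_0$ in that sphere with this property: for $w\in\Omega_v$, the set $C_{1,v}w\cap C_{2,v}w_0$ contains a vector whose projection to $U_0$ has nonzero norm. Shrink $\Omega_v$ so that its elements satisfy $h(w,u)\ne0$ and have projections of nonzero norm to $U_1$. Choose $\Lambda'$, preserving the lattice, with $\Lambda'w_0\subset\Omega_v$ at the finite places of $\mathcal T$. Let $w\in\Lambda'w_0$.

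*Step 1.* By strong approximation, the groups $\Gamma_i\cap\Lambda'$ generate a dense subgroup of the product of the groups $\mathrm{SU}(U)(F_v)$ over real $v\ne v_1$. So we may assume that $w\in\Omega_v$ for all $v\in\mathcal T\setminus\{v_1\}$.

*Step 2.* We arrange that the projection of $w$ to $U_1$ is primitive at all $\mathfrak p\notin\mathcal T$. To do so, replace $w$ by $gw$, with $g\in\Gamma_2$ fixing $u$ and close to $1$ at $\mathcal T\setminus\{v_1\}$. The number $h(w,u)$ is unchanged, so only the finitely many $\mathfrak p$ dividing its norm need attention.

Primitivity fails at a prime $\mathfrak P\mid\mathfrak p$ exactly when $gw$ is a nonzero multiple of $l_1$ modulo $\mathfrak P$. The component of $l_1$ in $U_2\cap u^\perp$ is nonzero modulo $\mathfrak P$. So the bad $g$ lie in one coset of the stabilizer of a line, which has index $>2$ in the reduction of $\mathrm{SU}(U_2\cap u^\perp)$. At most two primes $\mathfrak P$ divide $\mathfrak p$, so a good local choice exists. Strong approximation supplies $g$.

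*Step 3.* Consider the vectors $w'$ with
$$h(w',w')=h(w,w),\qquad h(w',l_1)=h(w,l_1),\qquad h(w',l_2)=h(w_0,l_2).$$
Their component in $U_0^\perp$ is fixed, and their component in $U_0$ ranges over a sphere $Y$ of nonzero norm. At every $v\ne v_1$, the condition $w'\in C_{1,v}w\cap C_{2,v}w_0$ defines a nonempty open subset of $Y(F_v)$. At $\mathfrak p\notin\mathcal T$, this subset contains all primitive points, by Step 2. Also $Y(F_{v_1})\ne\emptyset$. The Hasse principle and strong approximation for $\mathrm{SU}(U_0)$ give a rational $w'$ satisfying all these conditions.

By Witt's theorem, $w'\in G_1(F)w$. Strong approximation for the stabilizer of $w$ in $G_1$ then gives $w'\in\Gamma_1w$. Likewise $w'\in\Gamma_2w_0$. Hence $w\in\Delta w_0$. □

**Corollary 4.4.** *Let $\Delta$ be a group of isometries of a Hermitian space $(V',h)$ that preserves a lattice and contains a pseudo-reflection. Suppose the identity component of its Zariski closure is absolutely irreducible. If $\Delta$ is full on a subspace $U$ of real index $\ge3$, then it is full on $V'$.*

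*Proof.* An irreducible semisimple Lie algebra normalized by a pseudo-reflection is $\mathfrak{sl}$, $\mathfrak{so}$ or $\mathfrak{sp}$ [5, Theorem 1.4]. Ours contains $\mathfrak{sl}(U)$, which excludes the last two. So the Zariski closure contains $\mathrm{SU}(V')$.

If $U\ne V'$, density gives a pseudo-reflection $\tau\in\Delta$ whose direction has projections of nonzero norm to both $U$ and $U^\perp$. Lemma 4.3 applies to $U$ and $\tau U$ inside $U+\tau U$. This increases the dimension of $U$ by one, and we repeat. □

### 4.3. A first arithmetic subgroup

**Proposition 4.5.** *There is an absolute constant $C'$ such that, if $N\ge C'j^2$, then $\Gamma'$ is full on a subspace $U^+$ of real index $\ge8$ supported on the first $N$ strands.*

*Proof.* Regard elements of $L$ as blocks of length $k$. Put $\xi_0=\eta^8e_1$ if $t\ne-1$, and $\xi_0=\eta^8(e_1+\zeta e_2)$ if $t=-1$. Then
$$B(\xi_0,\xi_0)\ne0,\qquad 1+t-2B(\xi_0,\xi_0)\ne0.\tag{8}$$
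By Lemma 3.3, the word $(\xi_0,-\xi_0)$ occurs in a tail of bounded length. Substitute this tail for the second letter of $(\eta,t)$ and use Lemma 3.1(2). We get a tail $(T,\xi_0,-\xi_0)$ of bounded length in which $T$ begins with $\eta$.

Let $e$ be a large absolute constant, as required by (4) below. Put $J=30j+2e$, and take $Q$, $\mathcal G$ and $H$ from Proposition 4.1 with $A=30+e$.

*Claim: $(T,\xi,-\xi)$ is a tail for every $\xi\in H\xi_0$.*

Suppose this holds for $\xi$, and let $g=1+\eta^J\Xi\in\mathcal G$. Put
$$\delta=\eta^{e}(\eta^{30j}\Xi)\xi,\qquad w=t^{-1}\big(\eta^e+B(\xi,\delta)\big),$$
so that $g\xi=\xi+\eta^e\delta$. The letters of $\xi$ lie in a tail of bounded length, and the entries of $\eta^{30j}\Xi$ have cost $O(j)$ by Proposition 3.4. So (4) shows that $w/\eta$, and each letter of $\delta$ divided by $\eta$, have cost $O(j)$. By Lemma 3.3(2),(5), there is a root $x=(-1,S,\delta)$ of length $O(j)$.

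Substitute a tail containing $w/\eta$ into the first letter of $T$. Then move the block $\xi$ and insert zeros, to obtain a root
$$y=(-1,\dots,w,0,\dots,0,\xi,\dots).$$
Place $x$ so that its letter $-1$ is on the strand of $w$ and $\delta$ is on the strands of $\xi$. By (3),
$$B(y,x)=-tw+B(\xi,\delta)=-\eta^e.$$
Thus $\sigma_xy=y+\eta^ex$ gives a tail containing the block $g\xi$. Since $B(g\xi,g\xi)=B(\xi,\xi)$, the exchange lemma shows that $(T,g\xi,-g\xi)$ is a tail. As $\mathcal G$ is symmetric, the claim follows. The word $T$ never changes, so $O(j^2)$ strands suffice throughout.

Put $x_0=(-1,T)$, and let $\iota\xi=(0,\dots,0,\xi,-\xi)$ be placed after $x_0$. By (8), the space $U^+=Ex_0\perp\iota R$ is nondegenerate. By the claim, $\Gamma'$ contains the group $\Phi$ generated by the $\sigma_{x_0+\iota\xi}$ with $\xi\in H\xi_0$. This group acts trivially on $(U^+)^\perp$.

Let $H$ act on $U^+$ through $\iota$, fixing $x_0$. Then $\langle\Phi,H\rangle$ normalizes $\Phi$ and preserves $\mathcal Ox_0+\iota L$. By Proposition 4.1 it is full on $\iota R$, and hence also on $\sigma_{x_0+\iota\xi_0}(\iota R)$. These two hyperplanes meet in $\iota(\xi_0^\perp)$, which is nondegenerate by (8). By Lemma 4.3, $\Phi$ is normalized by an arithmetic subgroup of $\mathrm{SU}(U^+)$. By Lemma 4.2, $\Phi$ is full on $U^+$. □

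### 4.4. Proof of Theorem 2.1

Take $N=\lceil C'j^2\rceil$. For $C$ large, the hypothesis $m\ge C(\log d)^4$ allows the cabling of subsection 2.4. By Proposition 4.5 and Lemma 2.4, $\Gamma_W$ is full on a subspace $U^+$ of real index $\ge8$, supported on the first $m/48$ strands.

The identity component of the Zariski closure of $\Gamma_W$ is reductive and nonabelian. So it has an irreducible submodule $W_1\subset W\otimes\mathbb C$ of dimension $\ge2$. For a pseudo-reflection $\tau\in\Gamma_W$, we have $\tau W_1\cap W_1\ne0$, and hence $\tau W_1=W_1$. Since these elements generate the irreducible group $\Gamma_W$, we get $W_1=W\otimes\mathbb C$. By Corollary 4.4, $\Gamma_W$ is full on $W$.

By Proposition 2.2, $\Gamma$ now contains $\wedge^n$ of an arithmetic subgroup of $\mathrm{SU}(W)$. In particular, the identity component of its Zariski closure is irreducible on $V$. Let $I\subset W$ be the span of $n$ consecutive vectors $e_i$, and let $\tau\in\Gamma$ be the pseudo-reflection with direction $\wedge^nI$. The Gram matrix of $I$ is tridiagonal with nonzero off-diagonal entries, so its radical has dimension at most one.

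*Case 1: $n+1\le m/2$.* Take $I$ on the last $n+1$ strands, and choose a nondegenerate hyperplane $I'\subset I$. Put $W_2=(I')^\perp$ and $U=W_2\wedge(\wedge^{n-1}I')$.

*Case 2: $n+1>m/2$.* Take $I$ on the first $n+1$ strands, and choose a nondegenerate $W_2\supset I$ of dimension $n+1$. Put $U=\wedge^nW_2$.

In both cases $W_2\supset U^+$, and $U$ contains the direction of $\tau$. Moreover $U$ is similar to $W_2$ or its dual, and $\mathrm{SU}(W_2)$ acts on it through an isomorphism onto $\mathrm{SU}(U)$. Thus $U$ has real index $\ge8$.

Conjugate $\tau$ by an arithmetic subgroup of $\mathrm{SU}(W_2)$ contained in $\Gamma$. The conjugates have directions in $U$, so they act trivially on $U^\perp$. By Lemma 4.2, $\Gamma$ is full on $U$. By Corollary 4.4, it is full on $V$. □

### 4.5. Proof of Theorem 1.1

Choose $m_0$ so that $m\ge C(\log m)^4$ for all $m\ge m_0$. For $d\mid r$ with $d\ge3$, the space $V_d$ is the space $V$ of Theorem 2.1 with all $t_i$ equal to a primitive $d$-th root of unity $t$. Since $d\le m$, the monodromy on each $V_d$ is arithmetic.

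Let $\rho_d$ be the corresponding projective representation. By (a), every nontrivial normal subgroup of its image has finite index.

On the Veronese locus, consider the full twists on two and on three strands. Their images under $\rho_d$ have the same orders as $t^2$ and $t^3$, except that the second has infinite order when $t^3=1$. These two orders determine $d$, so the kernels of the $\rho_d$ are distinct. No kernel contains another, since by (a) this would make one of the images finite.

Hence $\rho_d(\ker\rho_{d'})$ has finite index in the image of $\rho_d$ whenever $d'\ne d$. Form an iterated commutator of the groups $\ker\rho_{d'}$ over all $d'\ne d$. It lies in each of these kernels, and by (a) its image under $\rho_d$ still has finite index. The monodromy group therefore has finite index in the product. This proves Theorem 1.1.

For $r=m$, the space $V_m$ is definite at one place by the signature formula of [16, §2.1]. It is therefore anisotropic, and Corollary 1.2 follows from Godement's compactness criterion. □
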